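\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
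\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lot}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\st}{st}

\title[Unramifiedness in partial weight $1$]{Unramifiedness of Galois representations attached to the coherent cohomology of Hilbert modular varieties in partial weight $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\fp$ be an unramified prime of a totally real field, lying above an odd prime $p$. We prove that the Hecke algebra acting on the coherent cohomology modulo $p^m$ of a Hilbert modular variety of level prime to $p$, in a weight equal to $1$ at $\fp$, carries a Galois pseudo-representation which is unramified at $\fp$ and whose trace at Frobenius is $T_\fp$. This holds in every cohomological degree and for arbitrary odd weights at the other primes above $p$, which may be ramified. Eisenstein classes are included and no nilpotent ideal is needed. For ramified $\fp$, and for $p=2$, we prove a weaker statement about eigenclasses modulo $p$, again in every degree.

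\noindent MSC: 11F80 (primary); 11F41, 11F33, 14G35

\noindent Keywords: Hilbert modular varieties, coherent cohomology, partial weight one, Galois representations
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $g\ge 2$, let $p$ be a prime number and let $\fp$ be a prime of $F$ above $p$, of ramification index $e$. Dimitrov and Wiese \cite{DW} proved that a Hilbert eigenform over $\overline{\F}_p$ of parallel weight $1$ and level prime to $p$ has a Galois representation which is unramified at $\fp$. As they point out, the method of Calegari and Geraghty \cite{CG} requires more, namely unramifiedness for torsion classes in all degrees of coherent cohomology. One also expects that only the part of the weight lying at $\fp$ should matter. This article deals with both extensions at once.

Let $\cO$ be the ring of integers of a large finite extension $L$ of $\Q_p$, with uniformiser $\varpi$ and residue field $\F$. Let $\Sigma$ be the set of embeddings $F\to L$ inducing $\fp$, and $\Sigma'$ the set of the remaining ones. Let $X/\cO$ be the Pappas--Rapoport model of the Hilbert modular variety of a sufficiently small level $K$ prime to $p$, and $\Xb$ a toroidal compactification with boundary $D$. Let $\cS$ be a finite set of primes containing those above $p$ and those at which $K$ is not hyperspecial. Fix a weight
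\[
k=(k_\tau)_{\tau\in\Sigma\sqcup\Sigma'},\qquad k_\tau\in\Z\text{ odd},\qquad k_\tau=1\text{ for }\tau\in\Sigma .
\]
The line bundle $\omega^k$ and the operators $T_\fq,S_\fq$, for $\fq\notin\cS$ and for $\fq=\fp$, are normalised in \S\ref{hmv} and \S\ref{corr}. Put
\[
\rH_m=\bigoplus_{i=0}^g\Big(\rH^i(\Xb,\omega^k/\varpi^m)\oplus \rH^i(\Xb,\omega^k(-D)/\varpi^m)\Big),
\]
and let $\T_m\subset\mathrm{End}_\cO(\rH_m)$ be the $\cO$-algebra generated by the $T_\fq,S_\fq$ with $\fq\notin\cS$. Frobenius elements are arithmetic. A two-dimensional pseudo-representation is written as a pair $(t,d)$ of a trace and a determinant.

\begin{thm}\label{thm:main}
Assume that $p$ is odd and $e=1$. For every $m\ge1$ there is a continuous two-dimensional pseudo-representation $(t,d)$ of $G_F$ with values in $\T_m$ such that, for all $\fq\notin\cS$ and also for $\fq=\fp$, it is unramified at $\fq$ and
\[
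t(\Frob_\fq)=T_\fq,\qquad d(\Frob_\fq)=S_\fq .
\]
In particular $T_\fp\in\T_m$.
\end{thm}

Nothing is assumed about the residual representations or about the other primes above $p$. At a non-Eisenstein maximal ideal $\fm$ the theorem gives a representation $G_F\to\GL_2(\T_{m,\fm})$ which is unramified at $\fp$.

Earlier results mostly concern degree $0$, and by duality degree $g$. For $F=\Q$ see \cite{Wi,CG,CS}. Deo, Dimitrov and Wiese \cite{DDW} extended \cite{DW} to Hecke algebras, and De Maria \cite{DM} allowed odd weights away from $\fp$. For $p$ unramified in $F$, Kansal, Levin and Savitt \cite[Theorem 1.3]{KLS} treat forms modulo $p$ with any weights away from $\fp$. In the degrees $0<i<g$ the closest result is that of Emerton, Reduzzi and Xiao \cite[Theorem 1.1]{ERX2}. They assume that the weight is parallel, that $g=2$, that $p>3$ is inert, that the residual image contains $\mathrm{SL}_2(\F_p)$ and that Frobenius has distinct residual eigenvalues. Their proof uses patching, and ours does not.

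Our second theorem is about eigenclasses, and allows $\fp$ to be ramified and $p$ to be $2$.

\begin{thm}\label{thm:ram}
Let $p$ and $e$ be arbitrary. Let $\theta$ be a system of eigenvalues of the $T_\fq,S_\fq$ \textup{(}$\fq\notin\cS$ or $\fq=\fp$\textup{)} occurring in $\rH_1\otimes\overline{\F}_p$, and let $\alpha_1,\alpha_2$ be the roots of $Z^2-\theta(T_\fp)Z+\theta(S_\fp)$. Assume that $p-1\nmid e$, or that $\alpha_1/\alpha_2\notin\F_p^\times$. Then $\theta$ has an attached semi-simple representation $\rho_\theta:G_F\to\GL_2(\overline{\F}_p)$, and for $j=1,2$ its restriction to a decomposition group at $\fp$ has an unramified quotient character taking $\Frob_\fp$ to $\alpha_j$.

If moreover $\alpha_1\ne\alpha_2$, or if $\rho_\theta$ is reducible, then $\rho_\theta$ is unramified at $\fp$ and $\rho_\theta(\Frob_\fp)$ has trace $\theta(T_\fp)$.
\end{thm}

The proof of Theorem~\ref{thm:main} has three steps. First, two copies of the weight $1$ cohomology embed in the $U$-ordinary cohomology of a line bundle at Iwahori level. This is a form, valid in all degrees, of Wiese's doubling \cite{Wi}, and it rests on Diamond's saving trace \cite{D2}. By the argument of Calegari and Specter \cite{CS}, it then suffices to show that this cohomology is ordinary in the Galois sense.

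Second, in regular weights the ordinary cohomology is concentrated in one degree, once the other primes above $p$ and the boundary have been dealt with. It therefore lifts to characteristic $0$. Such a statement is suggested by the higher Hida theory of Boxer and Pilloni \cite{BP1,BP2}; we prove it directly, from Fujita's vanishing theorem and a study of chains of isogenies. The other primes are handled with Hasse invariants on strata, following the idea of \cite{ERX1,Bo,GK}. The boundary is handled by going up an auxiliary tame tower.

Third, one has to pass from weight $1$ to regular weights. A spectral sequence would only give the result modulo a nilpotent ideal, which is not enough for doubling when the Hecke polynomial has a double root. We use instead a sequence of line bundles $E_1,E_2,\dots$ at Iwahori level, and show that in each degree the ordinary cohomology of one is a \emph{subquotient} of a cohomology group of the next (Proposition~\ref{prop:step}). The lattices used for this are built from Raynaud bundles, as in the `dicing' of \cite{DKS}. They are modelled on the gauges of \cite[\S8]{BO}.

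\subsection*{Further directions}
We expect Theorem~\ref{thm:main} to hold for all $p$ and $e$, but we do not prove this. The lattices of \S\ref{lattices} require $e=1$, and for $p=2$ their graded pieces fall just outside the range of Proposition~\ref{prop:vanish}. In particular, if $e>1$ or $p=2$, we do not treat irreducible $\rho_\theta$ with $\alpha_1=\alpha_2$. Nor do we consider weights which are even at some place of $\Sigma'$.

\section{Coherent cohomology of Hilbert modular varieties}

Let $\fo$ be the ring of integers of $F$, let $q=\Nm\fp$ and $n=|\Sigma|$. Fix a totally positive $\xi\in F$ which generates $\fp$ locally at $p$. We enlarge $L$ whenever convenient. For the facts recalled in \S\S\ref{hmv}--\ref{compact} we refer to \cite{RX,D1,D2,D3}.

\subsection{Hilbert modular varieties}\label{hmv}
The embeddings inducing a given prime above $p$ fall into \emph{blocks}, according to the embedding of the residue field which they induce. We order each block, and we let the block $b$ follow the block $b-1$ whose $p$-th power it is. The embeddings at one prime then form a cycle. We write $\tau-1$ for the predecessor of $\tau$, and put $p_\tau=p$ if $\tau$ is first in its block and $p_\tau=1$ otherwise.

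The scheme $X$ is smooth over $\cO$. It is the quotient, by the action of totally positive $p$-adic units of $F$ on polarisations, of a moduli space of abelian schemes $A$ with $\fo$-action, polarisation, level structure and Pappas--Rapoport filtration. A sheaf which is functorial in $A$ descends to $X$ when $\fo^\times\cap K$ acts trivially on it. We assume that these units have norm $1$. We freely use sheaves which do not descend as tensor factors of sheaves which do.

For each $\tau$ the de Rham cohomology of $A$ has a rank $2$ subquotient $\cP_\tau$. There are exact sequences
\begin{align}
&0\to\omega_\tau\to\cP_\tau\to\nu_\tau\to0,\label{hodge}\\
&0\to\nu_{\tau-1}^{p_\tau}\to\cP_\tau\to\omega_{\tau-1}^{p_\tau}\to0\qquad\text{(modulo $\varpi$)},\label{conj}
\end{align}
whose outer terms are line bundles, and which are functorial for isogenies respecting the filtrations. The composite $\omega_\tau\to\omega_{\tau-1}^{p_\tau}$ is a partial Hasse invariant. It vanishes on a smooth divisor $Z_\tau\subset X_\F$, on which $\omega_\tau\simeq\nu_{\tau-1}^{p_\tau}$. Put
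\[
\delta_\tau=\omega_\tau\nu_\tau,\quad \Omega_\tau=\omega_\tau\nu_\tau^{-1},\quad
\omega=\bigotimes_{\tau\in\Sigma\sqcup\Sigma'}\omega_\tau,\quad
\delta=\bigotimes_{\tau\in\Sigma\sqcup\Sigma'}\delta_\tau,\quad
\Omega^j=\bigotimes_\tau\Omega_\tau^{j_\tau},
\]
and $\omega^k=\omega\otimes\Omega^{(k-1)/2}$. A polarisation trivialises each $\delta_\tau$. Hence $\delta$ has a generator which every isogeny multiplies by its degree. For $N$ sufficiently divisible, $\delta_\tau^N/\varpi^m$ has a generator which is fixed by the isogenies that are isomorphisms at the prime of $\tau$.

For $\fq\notin\cS$, the operator $T_\fq$ is $\Nm\fq^{-1}$ times the sum of the pull-backs along the $\Nm\fq+1$ cyclic $\fq$-isogenies with source $A$. For $\fq\notin\cS$ or $\fq=\fp$, the operator $S_\fq$ is $\Nm\fq^{-1}$ times the pull-back along $A\to A/A[\fq]$. On the cohomology of $\omega^k$ the $S_\fq$ define an action of a ray class group of conductor prime to $p$. We call \emph{tame} the operators coming from prime-to-$p$ quasi-isogenies.

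\subsection{Compactifications}\label{compact}
We take $\Xb$ smooth and projective; its canonical bundle is $\bigotimes_\tau\Omega_\tau(-D)$. Sheaves on $\Xb$ are canonical extensions. Their cohomology does not depend on the cone decompositions, which we refine without comment. Let $X^*$ be the minimal compactification.

Fix a set $\cR$ of primes outside $\cS$, of density $0$, with the following property: for every $N$, the units which are congruent to $1$ modulo a suitable ideal supported on $\cR$ are $N$-th powers. Such a set exists by Chevalley's theorem \cite{Ch}. Indeed the primes required are only subject to Chebotarev conditions, so they can be taken as sparse as one likes and outside any given finite set. Let $X_\infty\to X$ be the pro-\'etale Galois cover obtained by shrinking $K$ at the primes of $\cR$. We write $\rH^i_\infty$ for the direct limit of cohomology groups along this tower. The tame operators at primes of $\cR$ are omitted from now on.

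\begin{lemma}\label{lem:boundary}
Let $\cM$ be a coherent sheaf on $\Xb$ which, near $D$, is the tensor product of the structure sheaf with an \'etale local system of finite $\cO$-modules. Then $\cM(-D)$ has no higher direct images on $X^*$, and $\rH^i_\infty(\cM(-D))\to\rH^i_\infty(\cM)$ is onto for $i>0$.
\end{lemma}

\begin{proof}
The completion of $\Xb$ above a cusp is the quotient of a formal torus embedding by a group $\Gamma\simeq\Z^{g-1}$ of units, and the local system gives a finite $\Gamma$-module $M$. By the usual toric computation, the completed direct images of $\cM(-D)$ are the cohomology groups of $\Gamma$ in the $q$-expansions with coefficients in $M$ and no constant term. They vanish in positive degree, because $\Gamma$ acts freely on the non-zero exponents. In the same way, the cohomology of $\cM$ on this component of $D$ is $\rH^i(\Gamma,M)$. For $i>0$ it dies on a subgroup of finite index, hence in the tower.
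\end{proof}

\subsection{Ampleness and vanishing}
Near the cusps the Hasse invariants trivialise a power of each $\omega_\tau$. Thus each element $\sum c_\tau\omega_\tau$ of $\Q^{\Sigma\sqcup\Sigma'}$ defines a $\Q$-line bundle on $X^*_\F$. We call these elements \emph{classes}; the class of $\nu_\tau$ is $-\omega_\tau$. The class of $\omega$ is pulled back from an ample class on the minimal compactification of the Deligne--Pappas model, over which $X$ is closed in a flag bundle. So there are ample classes arbitrarily close to that of $\omega$.

If $\gamma+\gamma'$ is ample, with $\gamma\in\Q^\Sigma$ and $\gamma'\in\Q^{\Sigma'}$, then \emph{$\gamma$ and $\gamma'$ are nef}. Indeed, division by the $\fp$-part of the kernel of the $|\F|$-Frobenius is a surjective endomorphism of $X^*_\F$ which multiplies $\gamma$ by $|\F|$ and fixes $\gamma'$. Hence $|\F|^s\gamma+\gamma'$ is nef for all $s\in\Z$. We call $\Omega^j$, for $j\in\Z_{>0}^{\Sigma'}$, \emph{positive} if its class is the $\Sigma'$-part of an ample class. If $\Sigma'$ is empty, the trivial bundle is positive.

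\begin{lemma}\label{lem:nef}
Let $W\subset X^*_\F$ be closed, $\kappa$ a class and $\Xi$ a space of classes of codimension $c$. Assume that, for each $v\in\Xi$, the class $\kappa+\epsilon v$ is nef on $W$ for small $\epsilon>0$. Then for every coherent sheaf $\cH$ supported on $W$ there is $N>0$ such that $\rH^i(X^*_\F,\cH\otimes\kappa^N\otimes\cM)=0$ for all $i>c$ and all line bundles $\cM$ which are nef on $W$.
\end{lemma}

\begin{proof}
We use induction on $c$. Let $\Theta$ be the set of $\tau$ with $p_\tau\omega_{\tau-1}+\omega_\tau\notin\Xi$; it is empty if $c=0$. The classes $p_\tau\omega_{\tau-1}-\omega_\tau$ for $\tau\in\Theta$ and $p_\tau\omega_{\tau-1}+\omega_\tau$ for $\tau\notin\Theta$ form a basis, because the product of the $p_\tau$ round each cycle exceeds $1$. So an ample class can be written $v+\eta$, where $v\in\Xi$ and $\eta$ is a combination of the divisors $Z_\tau$ with $\tau\in\Theta$.

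Fujita's theorem \cite{Fu} says that a coherent sheaf, twisted by a high power of an ample bundle, has no higher cohomology after any further nef twist. Replace $v+\eta$ by such a power. As $N\kappa-v$ is nef on $W$ for large $N$, the sheaf $\cH\otimes\eta\otimes\kappa^N\otimes\cM$ has no higher cohomology.

Since $\eta$ is trivial outside $\bigcup_{\tau\in\Theta}Z_\tau$, some coherent sheaf maps to both $\cH$ and $\cH\otimes\eta$ with kernels and cokernels supported on $\bigcup_{\tau\in\Theta}W\cap Z_\tau$. On $W\cap Z_\tau$ we may enlarge $\Xi$ by the trivial class $p_\tau\omega_{\tau-1}+\omega_\tau$. By induction, the twists of these kernels and cokernels have no cohomology in degrees $\ge c$. The lemma follows.
\end{proof}

\subsection{Coefficient sheaves}\label{coeff}
Let $G'$ be the product of the $\fp'$-divisible groups of $A$ for the primes $\fp'\neq\fp$ above $p$, taken with its $\fo$-action, its filtration and its polarisation up to a unit. By Serre--Tate theory, the completed local ring of $X$ at $z\in X(\overline{\F}_p)$ is a power series ring in $n$ variables over the deformation ring $R'_z$ of $G'_z$.

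Let $\cV$ be a finite direct sum of bundles $\Omega^j$ with $j\in\Z^{\Sigma'}$. Its completed stalk at $z$ is extended from an $R'_z$-module which is functorial in $G'_z$. On the locus where $G'$ is ordinary, which contains the boundary, each $\cV/\varpi^m$ comes from an \'etale local system. We call a coherent subsheaf of $\cV$ containing some $\varpi^m\cV$ \emph{invariant} if
\begin{enumerate}[(i)]
\item its completed stalks are extended from $R'_z$-submodules, which correspond under all isomorphisms $G'_z\simeq G'_{z'}$;
\item where $G'$ is ordinary, it comes from a local subsystem.
\end{enumerate}
A \emph{coefficient sheaf} is a quotient $\cG/\cG'$ of invariant subsheaves of some $\cV$. Morphisms are required to be invariant in the same two senses. The coefficient sheaves killed by $\varpi^m$ form a noetherian abelian category $\cC_m$, with the usual kernels and cokernels. By (i), its objects and morphisms are equivariant for the tame correspondences. If $\Sigma'$ is empty, $\cC_m$ is the category of finite $\cO/\varpi^m$-modules.

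\begin{lemma}\label{lem:efface}
There are reduced invariant closed subschemes $\Xb_\F=W_0\supset W_1\supset\dots\supset W_s=\varnothing$, with $W_1$ the locus where $G'$ is not ordinary, positive bundles $\cB_l$, and invariant sections $h_l$ of $\cB_l$ over $W_l$ whose zero set is $W_{l+1}$.

Consequently, for $\cF\in\cC_m$ there are $\cF_l\in\cC_m$ supported on $W_l$, with $\cF_0=\cF$, such that $\cF$ embeds in $\bigoplus_l\cF_l\otimes\cB_l^N$ for all sufficiently divisible $N$.
\end{lemma}

\begin{proof}
Each $\omega_\tau$ is a positive rational combination of the divisors $Z_{\tau'}$ at its prime. So for $h_0$ we can take a product of partial Hasse invariants.

The de Rham cohomology of $G'$ defines a map from $X_\F$ to the bundle of full flags in the Hodge bundle over the stack of $F$-zips of type $(g-n,g-n)$. This stack has finitely many points, and their reduced automorphism groups are extensions of finite groups by unipotent groups \cite[Theorem 8.1]{PWZ}. On the closure of each point, a power of the determinant of the Hodge bundle has a section whose non-vanishing locus is that point. This is \cite[Theorem 3.2.3]{GK}, which applies for all $p$ since the character is minuscule; see also \cite{Bo}.

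Let $\mathfrak W$ be a non-empty reduced closed substack of the flag bundle, and $z$ an open point of its image. On the fibre of $\mathfrak W$ above $z$, a power of a relatively ample bundle has a non-zero section fixed by the unipotent group. A suitable elementary symmetric function of its translates is non-zero and fixed by the reduced automorphism group, and a $p$-power of it is fixed by the whole group scheme. After multiplication by a high power of the section attached to $z$, a power of it extends by zero to $\mathfrak W$, and its weight becomes positive. Noetherian induction on $\mathfrak W$ now gives the $W_l$ and $h_l$ for $l\ge1$.

If $\cF$ is supported on $W_l$, a sufficiently divisible power $h$ of $h_l$ lifts canonically to the scheme-theoretic support of $\cF$. By Artin--Rees we may assume that $h\cF$ contains no $h$-power torsion. Then $\cF$ embeds in $(\cF\otimes\cB_l^N)\oplus\cF/h\cF$. The second summand is supported on $W_{l+1}$, and we repeat.
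\end{proof}

We shall use injective objects $\cJ$ of the ind-category of $\cC_m$. Every cohomology class with coefficients in $\cJ$ comes from a subobject $\cF\in\cC_m$, and the inclusion factors as
\begin{equation}\label{factor}
\cF\to\bigoplus_l\cF_l\otimes\cB_l^N\to\cJ
\end{equation}
for all sufficiently divisible $N$.

\section{Hecke operators}

Up to \S\ref{doubling} inclusive, $p$ and $e$ are arbitrary.

\subsection{The correspondence at $\fp$}\label{corr}
Let $Y$ be the Iwahori level model of \cite{D2}. It classifies isogenies $\psi:A_0\to A_1$ of degree $q$, with kernel in $A_0[\fp]$, which respect the filtrations. Let $\pi_1,\pi_2:Y\to X$ be the source and the target. Passing to $\psi':A_1\to A_0/A_0[\fp]$ is an automorphism $w$ of $Y$ with $\pi_1w=\pi_2$.

For $\tau\in\Sigma$ let $x_\tau$ and $y_\tau$ be the maps induced by $\psi^*$ on $\omega_\tau$ and on $\nu_\tau$. They are sections of $\cK_\tau=\pi_1^*\omega_\tau\otimes\pi_2^*\omega_\tau^{-1}$ and of $\cK_\tau^{-1}$. Locally they make $Y$ smooth over
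\begin{equation}\label{locmod}
\bigotimes_{\tau\in\Sigma}\cO[x_\tau,y_\tau]/(x_\tau y_\tau-\tau(\xi)).
\end{equation}
Thus $Y_\F$ is the union of the smooth schemes
\[
Y_I=\{x_\tau=0\text{ for }\tau\in I,\ y_\tau=0\text{ for }\tau\in\Sigma\setminus I\},\qquad I\subset\Sigma.
\]
Only $Y_\varnothing$ and $Y_\Sigma$ contain ordinary points. Both projections are finite on them, and $\pi_2:Y_\varnothing\to X_\F$ and $\pi_1:Y_\Sigma\to X_\F$ are isomorphisms. We use the following results of Diamond \cite[Theorems A, B, C]{D2}.
\begin{enumerate}[(D1)]
\item The dualising sheaf of $Y$ is $\pi_1^*\omega\otimes\pi_2^*(\omega\delta^{-1})$.
\item The non-empty geometric fibres of $\pi_1|_{Y_I}$ are products of $(\PP^1)^s$ with a local Artinian scheme, where $s$ depends only on $I$.
\item The complexes $\rR\pi_{1*}\cO_Y$ and $\rR\pi_{1*}\pi_2^*\omega$ are vector bundles of rank $q+1$. There is a morphism $\st:\pi_{1*}\pi_2^*\omega\to\omega$, the saving trace, equal to $q^{-1}\mathrm{tr}\circ\psi^*$ on the generic fibre.
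\end{enumerate}
The saving trace extends to toroidal compactifications \cite[\S5]{D3}. It defines $T_\fp$ on $\rH_m$.

A completed local ring of $Y$ is the completed tensor product of $R'_z$ with a flat $\cO$-algebra, and $\psi$ is an isomorphism on $G'$. So a coefficient sheaf $\cF$ satisfies $\pi_1^*\cF\simeq\pi_2^*\cF$ canonically, and these pull-backs have no higher Tor.

Modulo $\varpi$ the map $\psi^*$ has rank one on $\cP_\tau$. Computing its image on $Y_I$ by \eqref{hodge} and by \eqref{conj}, we obtain an isomorphism
\begin{equation}\label{inout}
\left.\begin{array}{ll}\omega_\tau(A_0)&\text{if }\tau\notin I\\ \nu_\tau(A_1)&\text{if }\tau\in I\end{array}\right\}
\simeq
\left\{\begin{array}{ll}\omega_{\tau-1}(A_1)^{p_\tau}&\text{if }\tau-1\notin I\\ \nu_{\tau-1}(A_0)^{p_\tau}&\text{if }\tau-1\in I.\end{array}\right.
\end{equation}

\subsection{The operators $T$ and $U$}\label{links}
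Let $R$ be $\cO$ or a quotient of $\cO$, and let $\cF$ be a complex of coefficient sheaves over $R$, or of direct limits of such. Let $V$ be a vector bundle on $X_R$ with a map $\phi:\pi_2^*V\to\pi_1^*V$. When $V$ is an automorphic bundle, the composite of $\pi_2^*$, $\phi$ and $\st$ is an endomorphism $T$ of
\[
\rH^i[V;\cF]=\rH^i(\Xb_R,\omega\otimes V\otimes\cF),
\]
and likewise of the group $\rH_c^i[V;\cF]$ obtained by twisting by $-D$. Unless we say otherwise, $\phi=\psi^*$.

A \emph{link} over $R$ consists of a coherent sheaf $E$ on $Y_R$, a vector bundle $V$ on $X_R$, and maps
\[
\pi_2^*V\xrightarrow{\ \beta\ }E\xrightarrow{\ \alpha\ }\pi_1^*V,
\]
all equivariant for the tame correspondences. It defines a morphism
\begin{equation}\label{defu}
u:\rR\pi_{1*}(\pi_2^*\omega\otimes E)\xrightarrow{\alpha}\pi_{1*}\pi_2^*\omega\otimes V\xrightarrow{\st}\omega\otimes V\xrightarrow{\beta}\rR\pi_{2*}(\pi_2^*\omega\otimes E),
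\end{equation}
and hence an endomorphism $U$ of
\[
\rH^i(E;\cF)=\rH^i(\Yb_R,\pi_2^*\omega\otimes E\Lot\pi_2^*\cF).
\]

Here is how the boundary is treated. Over the ordinary locus the $\pi_i$ are finite, and $u$ is a morphism of sheaves. Near the boundary, every $E$ whose cohomology we take is a line bundle contained in $\cO_Y[1/p]$, or a direct summand of a reduction of one, so it has a canonical extension. The map $u$ preserves canonical extensions: by normality this can be checked in characteristic $0$, where $u$ is the usual operator \eqref{genericU}. By Mayer--Vietoris, $u$ therefore extends to the compactifications, functorially in $E$ and $\cF$. No extension of $V$ is needed. When $V$ is automorphic, our maps $\alpha$ and $\beta$ are given near the boundary by monomials in the Hasse invariants, or are zero, so they extend as well.

The operators $T$ and $U$ commute with the tame operators and are compatible with long exact sequences. They act locally finitely, and a superscript `$\ord$' denotes the part on which they are invertible. Links can be tensored, and they have three further formal properties.
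\begin{enumerate}[(L1)]
\item Two links with the same $E$ have the same $u$ if there is a map between their vector bundles which commutes with $\alpha$ and $\beta$. Links joined by a chain of such maps are called \emph{equivalent}.
\item If $V$ is automorphic and $\phi=\alpha\beta$, then $\rH^i(E;\cF)^\ord\simeq\rH^i[V;\cF]^\ord$, with $U$ corresponding to $T$. Indeed $U$ and $T$ are the two composites of one pair of maps.
\item By base change, $u$ depends only on $E$ and on the \emph{kernel} $\beta\alpha$. This is a map between the two pull-backs of $E$ to the derived fibre product $Y_R\times_{X_R}Y_R$, which classifies chains $A_0\to A_1\to A_2$.
\end{enumerate}

\subsection{Regular weights}
For $a\in\Z^\Sigma$ put
\[
\cN^a=\bigotimes_{a_\tau>0}\omega_\tau^{a_\tau}\otimes\bigotimes_{a_\tau<0}\nu_\tau^{-a_\tau},\qquad |a|=(|a_\tau|)_\tau,\qquad I(a)=\{\tau:a_\tau<0\}.
\]
On $\cN^a$ the map $\phi$ is the corresponding monomial in the $x_\tau$ and $y_\tau$. Let $(\mathbf e_\tau)$ be the basis of $\Z^\Sigma$ and $\one=\sum\mathbf e_\tau$. Let $\Lambda$ be the lattice spanned by the vectors $\mathbf h_\tau=p_\tau\mathbf e_{\tau-1}-\mathbf e_\tau$. We always assume $|a|\in\Lambda$, so that $\cN^a$ descends to $X_\F$. We call $a$ \emph{very regular} if all $|a_\tau|\ge1$ and some $|a_\tau|\ge2$. In the next two statements $R=\F$.

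\begin{lemma}\label{lem:move}
\begin{enumerate}[(a)]
\item If $|a_\tau|\ge2$, then $\rH^*[\cN^a;\cF]^\ord$ lies in a long exact sequence whose two other terms are each either zero or of the form $\rH^*[\cN^{a'};\cF]^\ord$ with $|a'|=|a|+\mathbf h_\tau$.
\item For $a$ very regular, the Hecke module $\rH^i[\cN^a;\cF]^\ord$ depends on $a$ only through $I(a)$.
\end{enumerate}
The same holds for $\rH^i_c$.
\end{lemma}

\begin{proof}
Replace one factor $\omega_\tau$ or $\nu_\tau$ of $\cN^a$ by $\cP_\tau$. In the filtration \eqref{hodge} of the resulting bundle, one graded piece is $\cN^a$. The other contains both $\omega_\tau$ and $\nu_\tau$, so it has $\phi=0$, because $x_\tau y_\tau=0$. The filtration \eqref{conj} now gives (a).

If $a_{\tau-1}\ne0$, one graded piece of \eqref{conj} also has $\phi=0$. We then get an isomorphism which adds $\mathbf h_\tau$ to $|a|$ and keeps the signs. Moving one spare unit round the cycle in this way adds $(q-1)\mathbf e_\tau$ to $|a|$. Starting from a very regular weight, we can therefore make all entries at least $2$, and then add any positive multiple of $(q-1)\one$. After adding a large multiple, we can add any given element of $\Lambda$. This proves (b).
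\end{proof}

\begin{prop}\label{prop:vanish}
Let $a$ be very regular, $I=I(a)$ and $\cF\in\cC_1$.
\begin{enumerate}[(a)]
\item If $\cB$ is positive and $N$ is sufficiently divisible, then $\rH^i_c[\cN^a;\cF\otimes\cB^N]^\ord=0$ for $i>|I|$.
\item $\rH^i[\cN^a;\cF]^\ord=0$ for $i<|I|$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: chains of isogenies.} Let $r=4n+4$. Let $P$ be the derived fibre product over $X_\F$ of $r$ copies of $Y_I$. It classifies chains $A_0\to\dots\to A_r$; let $f_i:P\to X_\F$ be given by $A_i$. The complexes
\[
\cG_i=\tau_{\le0}\rR f_{i*}\cO_P\qquad(i=0,r)
\]
are bounded and coherent, and are supported on the image $W^{(i)}$ of $f_i$.

Since $\phi$ factors through restriction to $Y_I$, base change shows that $T^r$ is $f_r^*$ followed by a trace along $f_0$. The first map factors through the twist by $\cG_r$. The second is induced by a morphism whose source is a module over $\rR f_{0*}\cO_P$, so it factors through the twist by the derived dual $\cG_0^\vee$. It is therefore enough to prove the vanishing, without `$\ord$', after tensoring with $\cG_r$ in (a) and with $\cG_0^\vee$ in (b). These complexes depend only on $I$, and by Lemma~\ref{lem:move} we may change $a$ provided we keep $I$.

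If $I\ne\varnothing,\Sigma$, the sets $W^{(i)}$ are proper and avoid the boundary. If $I=\varnothing$ or $\Sigma$, we take instead $\cG_i=\cO$ and $W^{(i)}=X^*_\F$.

\emph{Step 2: a nef class.} Let $w_\tau$ be the class of $\omega_\tau$ if $\tau\notin I$, and of $\nu_\tau$ if $\tau\in I$. We claim that there are $\kappa=\sum_{\tau\in\Sigma}\kappa_\tau w_\tau$, with all $\kappa_\tau\ge0$, and $\Xi\subset\Q^\Sigma$ of codimension $|I|$, which satisfy the nefness hypothesis of Lemma~\ref{lem:nef} on $W^{(r)}$. For $I=\Sigma$ take $\kappa=0$, and for $I=\varnothing$ take the $\Sigma$-part of an ample class close to that of $\omega$.

Otherwise put $w_\tau(i)=f_i^*w_\tau$ and identify $\Sigma$ with $\Z/n$. Consider a walk on the intervals $(i,i+1)$ which at time $\tau\in\Z$ crosses one integer, downwards if $\tau\notin I$ and upwards if $\tau\in I$. To a crossing of $i$ at time $\tau$ attach the class $w_\tau(i)$. Relation \eqref{inout} says exactly that, as long as the walk stays between $0$ and $r$, each class is $p_\tau$ times the preceding one.

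For $\tau\notin I$, start a walk by crossing $r$ at time $\tau$. If it comes back to $r$, it does so within $n$ steps, at a time $\tau'\in I$. Then $w_{\tau'}-cw_\tau$ is numerically trivial on $W^{(r)}$ for some $c>0$. If it never comes back, call $\tau$ \emph{free}. Let $\Xi$ be spanned by these trivial classes and by the $w_\tau$ with $\tau$ free. It has dimension $n-|I|$. If no $\tau$ is free, take $\kappa=0$.

If some $\tau$ is free, the walk drifts downwards. Let $i=r/2$. Every crossing of $i$, traced backwards until it first reaches $r$, lies on the walk of exactly one free time. Hence for $\gamma=\sum_{\tau\in\Sigma}\gamma_\tau\omega_\tau$ we have $f_i^*\gamma=f_r^*\kappa(\gamma)$, where $\kappa(\gamma)$ is a combination of the free $w_\tau$. The coefficient of a free $w_\tau$ has the form
\[
c_1\gamma_{\tau_1}-c_2\gamma_{\tau_2}+\dots+c_{2s+1}\gamma_{\tau_{2s+1}},\qquad 0<c_1\le c_2\le\dots\le c_{2s+1},
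\]
where $\tau_1<\tau_2<\cdots$ are the times at which its walk crosses $i$. Each element of $\Sigma$ occurs exactly once in these sums. So $\gamma\mapsto\kappa(\gamma)$ maps onto the span of the free $w_\tau$, and the coefficients are positive when all $\gamma_\tau$ are close to $1$. Take such a $\gamma$ which is the $\Sigma$-part of an ample class, and put $\kappa=\kappa(\gamma)$. All elements of $\Q^\Sigma$ near $\gamma$ are nef, and nefness descends along $P\to W^{(r)}$. The claim follows.

Passing to the dual isogenies reverses the chain and replaces $I$ by its complement. So there are also $\kappa'=-\sum\kappa'_\tau w_\tau$, with all $\kappa'_\tau\ge0$, and $\Xi'\subset\Q^\Sigma$ of codimension $n-|I|$, which satisfy the hypothesis on $W^{(0)}$.

\emph{Step 3: proof of (a).} Apply Lemma~\ref{lem:nef} to $\kappa+[\cB]$ and $\Xi\oplus\Q^{\Sigma'}$, passing to $X^*$ by Lemma~\ref{lem:boundary}. As $\cG_r$ lies in degrees $\le0$, the complex
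\[
\omega\otimes\cN^a\otimes\kappa^N\otimes\cB^N(-D)\otimes\cF\Lot\cG_r
\]
has no cohomology in degrees $>|I|$ for $N$ sufficiently divisible. Since $\cN^a\otimes\kappa^N\simeq\cN^{a'}$ with $a'$ very regular and $I(a')=I$, this proves (a).

\emph{Step 4: proof of (b).} Let $\cH$ be a coherent sheaf on $\Xb_\F$, of the kind considered in Lemma~\ref{lem:boundary}, whose completed stalks are extended from the rings $R'_z$. If it is non-zero, its support has dimension $n+s$ with $s\ge0$. We claim that, for any automorphic line bundle $\cM$ and $N$ sufficiently divisible,
\begin{equation}\label{dualvan}
\rH^j(\Xb_\F,\cM\otimes\kappa'^N(-D)\otimes\cH\Lot\cG_0)=0\qquad\text{for }j>n-|I|+s.
\end{equation}
After filtering $\cH$, we may assume that it is supported on some $W_l$ and has no $h_l$-torsion. By Lemma~\ref{lem:nef}, applied to $\kappa'+[\cB_l]$ and $\Xi'\oplus\Q^{\Sigma'}$, there is $N_0$ such that the vanishing holds for $\cH\otimes\cB_l^{N_0}$ in all degrees $>n-|I|$, for all sufficiently divisible $N$. The cokernel of $h_l^{N_0}:\cH\hookrightarrow\cH\otimes\cB_l^{N_0}$ has support of smaller dimension. So \eqref{dualvan} follows by induction on $s$.

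Apply this to the sheaves $\mathcal{E}xt^c(\cF,\cO_{\Xb_\F})$, for which $s\le g-n-c$. We find that \eqref{dualvan} holds for $\cF^\vee$ in place of $\cH$ in all degrees $j>g-|I|$. By Serre duality, $\omega\otimes\cN^a\otimes\kappa'^{-N}\otimes\cF\Lot\cG_0^\vee$ has no cohomology in degrees $<|I|$. Again $\cN^a\otimes\kappa'^{-N}\simeq\cN^{a'}$ with $a'$ very regular and $I(a')=I$, and (b) follows.
\end{proof}

By d\'evissage, the proposition holds for all $\cF\in\cC_m$ and for any pair $(\cN,\phi)$ lifting $\cN^a$ to $\cO/\varpi^m$. It holds at every level of the tower.

\begin{cor}\label{cor:amp}
Let $a$ be very regular, $I=I(a)$, and let $(\cN,\phi)$ be a lift of $\cN^a$ to $R$. Let $\cJ$ be an injective object of the ind-category of $\cC_m$. Then $\rH^i_\infty[\cN;\cJ\Lot_\cO R]^\ord$ vanishes unless $i=|I|$ or $i=|I|-1$. If $R=\cO$, it vanishes unless $i=|I|$.
\end{cor}

\begin{proof}
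For $\cF\in\cC_m$, the cohomology sheaves of $\cF\Lot_\cO R$ are coefficient sheaves. They lie in degrees $0$ and $-1$, and in degree $0$ if $R=\cO$. Part (b) of the proposition gives the lower bound. Part (a) and \eqref{factor} give the upper bound for $\rH^i_c$ at each level. The proof of Lemma~\ref{lem:boundary} shows that the boundary contributes nothing in positive degrees in the limit.
\end{proof}

\subsection{Raynaud bundles}
For a block $b\subset\Sigma$, let $\cA_b$ be the direct summand of the augmentation ideal of $A[\fp]$ on which $\F_q^\times$ acts by the Teichm\"uller lift of $b$. On $Y$ put $H=\psi(A_0[\fp])=\ker\psi'$, and define $\cL_b$ in the same way from $H$. It is a line bundle, as one sees on the generic fibre. The maps $A_0[\fp]\twoheadrightarrow H\hookrightarrow A_1[\fp]$ make $(\cL_b,\cA_b)$ a link, in which $\beta$ is onto and $\alpha$ is locally split. We write $\Delta_b$ for the components $\cA_b\to\cA_{b-1}^{\otimes p}$ and $\cL_b\to\cL_{b-1}^p$ of the $p$-fold comultiplication.

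\begin{lemma}\label{lem:raynaud}
Let $\tau$ be the last element of $b$. Modulo $\tau(\xi)$ there are functorial subbundles $\nu_\tau\subset\cA_b'\subset\cA_b$, where $\nu_\tau$ consists of primitive elements and $\cA_b/\cA_b'=\omega_\tau$. Moreover:
\begin{enumerate}[(a)]
\item modulo $y_\tau$, the map $\beta$ induces $\pi_2^*\omega_\tau\simeq\cL_b$;
\item modulo $x_\tau$, the map $\alpha$ induces $\cL_b\simeq\pi_1^*\nu_\tau$;
\item $\Delta_b:\cL_b\to\cL_{b-1}^p$ has the same divisor as $\prod_{\sigma\in b}x_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cotangent space of $A[\fp]$ is that of $A$ modulo $\fp$, and it has $\omega_\tau/\tau(\xi)$ as a quotient. This defines $\cA'_b$. The primitive elements of $A[\fp]$ form the Lie algebra of its Cartier dual, which is the $\fp$-torsion in $\mathrm{Lie}(A^\vee)=\rH^1(A,\cO_A)$. Modulo $\tau(\xi)$ this contains $\nu_\tau$. The resulting map $\nu_\tau\to\cA_b$ is injective on every fibre. The composite $\nu_\tau\to\omega_\tau$ vanishes on the ordinary locus, because a group of multiplicative type has no non-zero additive characters. Hence it vanishes everywhere.

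The cotangent space of $H$ is the cokernel of $\psi'^*$ on differentials, and it has $\pi_2^*\omega_\tau/y_\tau$ as a quotient. So $\cL_b/y_\tau$ maps onto $\pi_2^*\omega_\tau/y_\tau$, which gives (a). The primitive elements of $H$ form the kernel of $\psi'^*$ on $\mathrm{Lie}(A_0^\vee)$. Modulo $x_\tau$ this contains $\pi_1^*\nu_\tau$. So the line subbundle $\pi_1^*\nu_\tau$ lies in the line subbundle $\alpha(\cL_b)$, which gives (b).

By Raynaud's presentation \cite[\S1.4]{Ra} of the Cartier dual of $H$, the $b$-part of its cotangent space is the cokernel of the transpose of $\Delta_b$. It is also the cokernel of the transpose of $\psi'^*$ on the $b$-part of $\mathrm{Lie}(A_0^\vee)$, a map with determinant $\prod_{\sigma\in b}\sigma(\xi)/y_\sigma$. Comparing Fitting ideals gives (c).
\end{proof}

Let $(E,V)$ be a link killed by $\tau(\xi)$. By (a), (b) and (L1):
\begin{equation}\label{reduce}
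\parbox{0.82\textwidth}{the link $(E\otimes\cL_b,V\otimes\cA_b)$ is equivalent to one with bundle $V\otimes\omega_\tau$ if $y_\tau E=0$, and to one with bundle $V\otimes\nu_\tau$ if $x_\tau E=0$.}
\end{equation}
By (c), $\bigotimes_b\Delta_b$ identifies $\bigotimes_b\cL_b^{p-1}$ with $\cK=\bigotimes_{\tau\in\Sigma}\cK_\tau$. We view $\cK$ inside $\cO_Y[1/p]$ by means of the section $x=\prod x_\tau$. For $r\ge1$ let $E_r$ be the link
\[
E_r=\bigotimes_b(\cL_b,\cA_b)^{\otimes r(p-1)},
\]
whose sheaf is $\cK^r$. In characteristic $0$, an isogeny $\psi_2:A_1\to A_2$ either kills the group $H$ of $\psi$, or maps it isomorphically onto the group $H$ of $\psi_2$. Hence on the generic fibre of $E_r$,
\begin{equation}\label{genericU}
(uf)(\psi)=q^{-1}\sum_{\psi_2\ne\psi'}\psi_2^*f(\psi_2).
\end{equation}

\subsection{Doubling}\label{doubling}

\begin{prop}\label{prop:double}
Let $\cF=\Omega^{(k-1)/2}/\varpi^m$ and $M=\rH^i(\Xb,\omega^k/\varpi^m)$. There is an injection $M^2\to\rH^i(E_1;\cF)^\ord$, equivariant for the tame operators, under which
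\[
U(f_0,f_1)=(-S_\fp f_1,\ f_0+T_\fp f_1).
\]
\end{prop}

\begin{proof}
We have $\pi_2^*\omega\otimes\cK=\pi_1^*\omega$. Put $j_0=\pi_1^*$ and $j_1=x\pi_2^*$. Let $w^*:\pi_{1*}\pi_2^*\omega\to\pi_{2*}\pi_1^*\omega$ be the isomorphism given by $w$ and by $q^{-1}$ times the pull-back along $A_0\to A_0/A_0[\fp]$. We claim that
\[
uj_0=j_1,\qquad ux=j_1\circ\st-w^*.
\]
By (D3) and the symmetry $w$, these are identities between morphisms of vector bundles on $X$. They can therefore be checked on the generic fibre, where they follow from \eqref{genericU}. After tensoring with $\cF$ and taking cohomology, they give $Uj_0=j_1$ and $Uj_1=j_1T_\fp-j_0S_\fp$.

The trace of the locally free algebra $\pi_{1*}\cO_Y$ gives a map $\varrho:\rH^i(E_1;\cF)\to M$, with $\varrho j_0=q+1$ and $\varrho j_1=qT_\fp$. So the composite of $(j_0,j_1)$ with $(\varrho,\varrho U)$ is
\[
\begin{pmatrix}q+1&qT_\fp\\ qT_\fp&qT_\fp^2-(q+1)S_\fp\end{pmatrix}.
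\]
As $S_\fp$ is invertible and $q$ is nilpotent on $M$, this matrix is invertible. Thus $(j_0,j_1)$ is injective, and $U$ is invertible on its image.
\end{proof}

\subsection{From $E_r$ to $E_{r+1}$}\label{lattices}
In this subsection and the next, $p$ is odd and $e=1$. The blocks in $\Sigma$ are then single embeddings, and $\tau(\xi)$ is $p$ times a unit. Put
\[
\cL_\tau^+=x_\tau^{-1}\cL_\tau,\qquad \cA_\tau^+=p^{-1}\{f\in\cA_\tau: f\bmod p\in\nu_\tau\}.
\]
The second sheaf is a vector bundle containing $\cA_\tau$. Lemma~\ref{lem:raynaud}(b) gives $\alpha(\cL^+_\tau)\subset\pi_1^*\cA_\tau^+$. Lemma~\ref{lem:raynaud}(a) and the inclusion $\nu_\tau\subset\cA'_\tau$ give $\beta(\pi_2^*\cA_\tau^+)\subset p^{-1}y_\tau\cL_\tau=\cL_\tau^+$. So $(\cL_\tau^+,\cA_\tau^+)$ is a link.

Since $\Delta_\tau$ kills primitive elements modulo $p$, it extends to $\cA_\tau^+\to\cA_{\tau-1}^{\otimes p}$. By Lemma~\ref{lem:raynaud}(c) it identifies $\cL_\tau^+$ with $\cL_{\tau-1}^p$. Therefore
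\begin{equation}\label{plus}
(\cL_\tau^+,\cA_\tau^+)\text{ is equivalent to }(\cL_{\tau-1},\cA_{\tau-1})^{\otimes p}.
\end{equation}

Let $\cO_\infty$ be the direct image on $X$ of the structure sheaf of $X_\infty$. We also allow coefficients $\cJ\otimes\cO_\infty$, extended to the boundary by direct image from the compactified tower. Their cohomology is $\rH^*_\infty$ with coefficients in $\cJ$. Call a complex $\cF^\bullet$ in degrees $\ge0$ \emph{adapted} if each term is a direct sum of such sheaves, with $\cJ$ injective in the ind-category of $\cC_m$.

Every $\cF\in\cC_m$ has an adapted resolution. To obtain one, tensor an injective resolution with the standard cochain resolution of the Galois cover $X_\infty\to X$. The latter stays exact at the boundary, where the stabilisers have order prime to $p$.

\begin{prop}\label{prop:step}
Let $(\cF^\bullet,\partial)$ be adapted. For all $r\ge1$ and all $i$, the module $\rH^i(E_r;(\cF^\bullet,\partial))^\ord$ is a subquotient of $\rH^i(E_{r+1};(\cF^\bullet,p\,\partial))^\ord$, compatibly with $U$ and the tame operators.
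\end{prop}

\begin{proof}
For $I\subset\Sigma$ let $E^I$ be the link obtained from $E_r$ by replacing, for each $\tau\in I$, one factor $(\cL_\tau,\cA_\tau)$ by $(\cL_\tau^+,\cA_\tau^+)$. Then $E^\varnothing=E_r$, and $E^\Sigma$ is equivalent to $E_{r+1}$ by \eqref{plus}. For a function $\mu$ from subsets of $\Sigma$ to $\Z$ satisfying $\mu(I)\le\mu(I\cup\{\tau\})\le\mu(I)+1$, put
\[
E(\mu)=\sum_Ip^{\mu(I)}E^I\subset E_r[1/p].
\]
The sum is taken both for the sheaves on $Y$ and for the bundles on $X$. The function $|I|$ gives $E_r$, and the constant function $j$ gives $p^jE^\Sigma$.

These lattices have a simple local form. Locally on $X$, the pair $\cA_\tau\subset\cA_\tau^+$ is a flat base change of a direct sum of pairs $\cO\subset\cO$ and $\cO\subset p^{-1}\cO$. The same is true of $\cL_\tau\subset\cL_\tau^+$, by the monomial basis of the $\tau$-th factor of \eqref{locmod}. Consider a tensor product of such rank one pairs, and let $I_0$ be the set of $\tau$ at which the pair is of the second kind. There $E(\mu)$ is $p^{\mu(I_0)-|I_0|}\cO$.

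It follows that the sheaf on $X$ is locally free, so that $E(\mu)$ is a link, and that the sheaf on $Y$ has no higher Tor with coefficient sheaves. It also follows that, if $\mu'$ exceeds $\mu$ by $1$ at $I$ and equals it elsewhere, then
\[
E(\mu)/E(\mu')\simeq Q_I:=E^I\Big/\Big(\sum_{\tau\notin I}pE^{I\cup\{\tau\}}+\sum_{\tau\in I}E^{I\setminus\{\tau\}}\Big).
\]
Any $\mu\le\mu'$ are joined by a sequence of such steps: among the $I$ with $\mu(I)<\mu'(I)$, raise $\mu$ at one which minimises $2\mu(I)-|I|$.

In the link $Q_I$ over $\cO/p$, the distinguished factor at $\tau\in I$ is $(\cL_\tau^+/\cL_\tau,\nu_\tau)$, and is killed by $x_\tau$. The one at $\tau\notin I$ is $(\cL_\tau/y_\tau,\cA_\tau/(p,\nu_\tau))$; it is killed by $y_\tau$, and it is equivalent to a link with bundle $\omega_\tau$. Applying \eqref{reduce} to the other factors, we see that $Q_I$ is equivalent to a link with bundle $\cN^a/p$ and $\phi=\psi^*$, where $|a|=r(p-1)\one$ and $I(a)=I$. As $p$ is odd, $a$ is very regular. By (L2) and Corollary~\ref{cor:amp},
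\begin{equation}\label{amp}
\parbox{0.82\textwidth}{the ordinary cohomology of $Q_I$ with coefficients in $\cF^c\Lot_\cO\cO/p$ lies in degrees $|I|-1$ and $|I|$.}
\end{equation}

Now define complexes $C$, $C'$, $C^-$, $C^+$ with terms $E(\mu_c)\otimes\pi_2^*\cF^c$, where $\mu_c(I)$ is respectively
\[
|I|,\qquad i-c,\qquad \max(|I|,i-c),\qquad \min(|I|,i-c).
\]
The lattices grow with $c$, so $\partial$ induces differentials. The complex $C$ is $E_r\otimes(\cF^\bullet,\partial)$. After rescaling its terms, $C'$ is $E^\Sigma\otimes(\cF^\bullet,p\,\partial)$. The map $C^-\to C^+$ factors through $C$, and also through $C'$.

The $c$-th column of the cone of $C^-\to C$ is built from the $Q_I$ with $|I|<i-c$. By \eqref{amp} this cone has no ordinary cohomology in degrees $\ge i$. The $c$-th column of the cone of $C\to C^+$ is built from the $Q_I$ with $|I|>i-c$, so that cone has no ordinary cohomology in degrees $<i$. On ordinary cohomology in degree $i$, therefore, $C^-\to C$ is surjective and $C\to C^+$ is injective. So the group attached to $C$ is the image of the map induced by $C^-\to C^+$, and this map factors through the group attached to $C'$.
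\end{proof}

\subsection{Large exponents}
For $I\subset\Sigma$ and $N>0$, consider the line bundle over $\cO$
\[
\cW_I=\delta^N\otimes\bigotimes_{\tau\in\Sigma\setminus I}\Omega_\tau^N\otimes\bigotimes_{\tau\in I}\Omega_\tau^{-N},
\]
with $\phi=\psi^*$. This definition makes sense for all $p$ and $e$. If $N$ is sufficiently divisible, then $\cW_I/\varpi^m=\cN^a/\varpi^m$ with $|a|=2N\one$ and $I(a)=I$, compatibly with all operators.

\begin{prop}\label{prop:deep}
Let $N$ be sufficiently divisible in terms of $m$, and let $r=N(p+1)/(p-1)$. For coefficients $\cF$ killed by $\varpi^m$,
\[
\rH^i(E_r;\cF)^\ord\simeq\bigoplus_{I\subset\Sigma}\rH^i[\cW_I;\cF]^\ord,
\]
compatibly with the tame operators and with $U$ corresponding to $T$.
\end{prop}

\begin{proof}
By \eqref{plus}, $E_r$ is equivalent to the product of the links $\cE_\tau^N$, where $\cE_\tau=\cL_\tau\otimes\cL_\tau^+$. Fix $\tau$ and drop it from the notation for $x_\tau,y_\tau$. On $Y_\F$, Lemma~\ref{lem:raynaud} identifies $\cE_\tau$ with $\pi_1^*\omega_\tau\otimes\pi_2^*\omega_\tau$ where $y=0$, and with $\pi_1^*\nu_\tau\otimes\pi_2^*\nu_\tau$ where $x=0$. Since $xy=0$, we obtain two further links on $Y_\F$,
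\[
\pi_2^*\omega_\tau^2\xrightarrow{x}\cE_\tau\xrightarrow{x}\pi_1^*\omega_\tau^2,\qquad
\pi_2^*\nu_\tau^2\xrightarrow{y}\cE_\tau\xrightarrow{y}\pi_1^*\nu_\tau^2 .
\]
Let $c_\omega$ and $c_\nu$ be their kernels in the sense of (L3), and let $c$ and $c^+$ be those of $\cL_\tau$ and $\cL_\tau^+$. We claim that $cc^+=c_\omega+c_\nu$ at every point $A_0\to A_1\to A_2$ of characteristic $p$.

Write $x,y$ for the first isogeny and $x',y'$ for the second. The inclusions $p\cL_\tau^+\subset\cL_\tau\subset\cL_\tau^+$ of links give $c^+x'=xc$ and $cy'=yc^+$. By Lemma~\ref{lem:raynaud}:
\begin{itemize}
\item if $y=y'=0$, then $c=x'$, so $cc^+=xx'=c_\omega$, while $c_\nu=0$;
\item if $x=x'=0$, then $c=y$, so $cc^+=yy'=c_\nu$, while $c_\omega=0$;
\item if $x\ne0$ and $y'\ne0$, then $c=0$, because $\nu_\tau\subset\cA'_\tau$;
\item if $y\ne0$ and $x'\ne0$, then $c^+x'=xc=0$, so $c^+=0$.
\end{itemize}
In the last two cases $c_\omega=c_\nu=0$. This proves the claim.

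A high $p$-power of each of the two new links lifts canonically to $\cO/\varpi^m$, and the lifted kernels have product zero. On a quasi-compact derived scheme with bounded structure sheaf, a section of a line bundle which vanishes at every point is nilpotent. Since $p$ is also nilpotent, the binomial formula gives $(cc^+)^N=c_\omega^N+c_\nu^N$ over $\cO/\varpi^m$ for $N$ sufficiently divisible.

By (L3) we may thus compute $U$ from a link with bundle $\bigotimes_\tau(\omega_\tau^{2N}\oplus\nu_\tau^{2N})=\bigoplus_I\cW_I/\varpi^m$. For this link $\alpha\beta$ is diagonal, because $xy=0$ modulo $\varpi$, and it equals $\psi^*$. Now apply (L2).
\end{proof}

\section{Galois representations}

\subsection{Ordinarity}
Here $p$ and $e$ are arbitrary. Let $\mathbf T$ be the polynomial ring over $\cO$ in $U$ and the $T_\fq,S_\fq$ with $\fq\notin\cS\cup\cR$. We call a $\mathbf T$-module \emph{classical} if it is finite free over $\cO$, it is diagonalisable over $\overline L$, and each of its eigensystems comes from a representation $\rho:G_F\to\GL_2(\overline L)$ such that:
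\begin{itemize}
\item for $\fq\notin\cS\cup\cR$, it is unramified at $\fq$, and $\Frob_\fq$ has trace $T_\fq$ and determinant $S_\fq$;
\item at $\fp$, it has an unramified quotient character taking $\Frob_\fp$ to $U$.
\end{itemize}
A $\mathbf T$-module is \emph{$\fp$-ordinary} if it is a directed union of subquotients of classical modules. This property passes to subquotients and direct sums.

\begin{prop}\label{prop:ord}
Let $N$ be sufficiently divisible in terms of $m$, and let $\cJ$ be injective in the ind-category of $\cC_m$. Then $\rH^i_\infty[\cW_I;\cJ]^\ord$, with $U$ acting as $T$, is $\fp$-ordinary.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:amp} we may assume $i=|I|$.

\emph{Cuspidal classes.} Fix a level in the tower, $\cF=\cG/\cG'\in\cC_m$ with $\cG'\subset\cG\subset\cV$, and a positive bundle $\cB$. We first show that, after replacing $\cB$ by a sufficiently divisible power, the image of
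\begin{equation}\label{interior}
\rH^i_c[\cW_I;\cF\otimes\cB]^\ord\to\rH^i[\cW_I;\cF\otimes\cB]^\ord
\end{equation}
is $\fp$-ordinary. By Proposition~\ref{prop:vanish}(a) for $\cG'/\varpi\cG'$ and Nakayama's lemma, $\rH^{i+1}_c[\cW_I;\cG'\otimes\cB]^\ord=0$. So the image of \eqref{interior} is a quotient of the corresponding image for $\cG$. By Proposition~\ref{prop:vanish}(b) for $\cV/\cG$, the latter embeds in the corresponding image $\Pi$ for $\cV$. By the same statement for $\cV/\varpi$, the module $\Pi$ is torsion free.

Now $\Pi[1/p]$ lies in the interior cohomology of automorphic line bundles whose weights $k'$ satisfy $k'_\tau=1\pm2N$ for $\tau\in\Sigma$ and $k'_\tau\ge3$ for $\tau\in\Sigma'$. By Harris \cite[Theorem 5.3]{Ha}, interior cohomology is represented by square-integrable automorphic forms. So it is semi-simple. In these weights the archimedean components are discrete series, and its eigensystems are those of holomorphic cusp forms of weight $(|k'_\tau-1|+1)_\tau$.

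The associated Galois representations \cite{Ta} are crystalline at $\fp$, with Hodge--Tate weights $0$ and $2N$ at each $\tau\in\Sigma$ and with Frobenius polynomial $Z^2-TZ+S_\fp$ \cite[Theorem 1]{Sk}. On $\Pi$ the operator $T$ is a unit and $S_\fp$ is divisible by $q^{2N}$. So this polynomial has a unit root $U\in\mathrm{End}(\Pi)$, and $U\equiv T$ modulo $\varpi^m$. By weak admissibility, the representations have the required unramified quotient. Thus $\Pi$ is classical, and the image of \eqref{interior} is $\fp$-ordinary.

If $i>0$, Lemma~\ref{lem:boundary} shows that any finite set of classes comes from $\rH^i_c[\cW_I;\cF]^\ord$, for some level and some $\cF\subset\cJ$. We then conclude by \eqref{factor}.

\emph{Degree $0$.} Let $I=\varnothing$, and again use \eqref{factor}. The sheaves $\cF_l$ with $l\ge1$ vanish near $D$, so they are covered by the first part. For $l=0$, a high power of $h_0$ has the same kernel on $\cF$ as restriction to the ordinary locus. So it remains to treat a finite submodule of the sections of $\omega\otimes\cW_\varnothing\otimes\cF$ on the ordinary locus, on which $T$ is invertible. For this we add level at the other primes above $p$, as in \cite[\S11]{KLS}.

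Let $\mathrm{Ig}$ be the finite \'etale Igusa cover of the formal ordinary locus which trivialises the multiplicative part and the \'etale quotient of $G'[p^{s}]$, with $s$ large. Over it $\cF$ is equivariantly a sum of sheaves $\cO_{\mathrm{Ig}}/\varpi^{m'}$ with $m'\le m$. We are reduced to a finite submodule $M$ of $\rH^0(\mathrm{Ig},\omega^{1+N'}/\varpi^m)$. Here $N'$ is any sufficiently divisible integer, different values being identified by powers of the Hasse invariant.

The cover $\mathrm{Ig}$, with its cusps added, is open and closed in the ordinary locus of the normalisation $X'$ of the minimal compactification of the Deligne--Pappas model in a Hilbert modular variety of level prime to $\fp$. The elements of $M$ extend to the cusps by Koecher's principle, and we extend them by zero to the other components. As $\omega$ is ample on $X'$, for large $N'$ they extend to $X'/\varpi^m$ and lift to $X'$.

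The lifts are classical forms of parallel weight $1+N'$. They generate a lattice stable under the tame operators and $T_\fp$. This lattice consists of forms which are integral along $\mathrm{Ig}$, and it maps equivariantly onto $M$. Its $T_\fp$-ordinary part is classical: for cusp forms we argue as above, and the representation of an Eisenstein series is a sum of two characters, one of which is the required unramified character at $\fp$. So $M$ is $\fp$-ordinary.
\end{proof}

\subsection{Proof of the main theorem}\label{main-proof}
Let $M=\rH^i(\Xb,\omega^k/\varpi^m)$, and choose $\cR$ so that the operators outside $\cS\cup\cR$ still generate the finite algebra $\T_m$. Let $\cF^\bullet$ be an adapted resolution of $\Omega^{(k-1)/2}/\varpi^m$. Choose $N$ and $r$ as in Propositions~\ref{prop:deep} and~\ref{prop:ord}, with $r>m$.

By Proposition~\ref{prop:double}, $M^2$ embeds in $\rH^i(E_1;\cF^\bullet)^\ord$. We apply Proposition~\ref{prop:step} $r-1$ times. Since $p^{r-1}\partial=0$, we find that $M^2$ is a subquotient of
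\[
\bigoplus_c\rH^{i-c}(E_r;\cF^c)^\ord\simeq\bigoplus_{c}\bigoplus_{I\subset\Sigma}\rH^{i-c}[\cW_I;\cF^c]^\ord .
\]
By Proposition~\ref{prop:ord}, $M^2$ is a subquotient of a classical module $\Pi$.

By Chebotarev's theorem, the traces and determinants of the representations attached to $\Pi$ form a pseudo-representation $(t,d)$ with values in the algebra of tame operators on $\Pi$. Let $\sigma$ be in the inertia group at $\fp$, and let $\varphi$ be any Frobenius element at $\fp$. In each representation $\rho$, the image of $\rho(\varphi)-U$ lies in the kernel of the unramified quotient, on which $\sigma$ acts by $\det\rho(\sigma)$. So for all $\gamma\in G_F$ we have on $\Pi$, and hence on $M^2$,
\begin{gather}
U^2-t(\varphi)U+d(\varphi)=0,\label{rel1}\\
t(\gamma\sigma\varphi)-d(\sigma)t(\gamma\varphi)=\big(t(\gamma\sigma)-d(\sigma)t(\gamma)\big)U.\label{rel2}
\end{gather}
The values of $t$ and $d$ act diagonally on $M^2$, whereas for $f\in M$
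\[
U(f,0)=(0,f),\qquad U^2(f,0)=(-S_\fp f,T_\fp f).
\]
Applying \eqref{rel1} to $(f,0)$ gives $t(\varphi)=T_\fp$ and $d(\varphi)=S_\fp$ on $M$. As $\varphi$ is arbitrary, $d(\sigma)=1$. The second coordinate of \eqref{rel2}, applied to $(f,0)$, then gives $t(\gamma\sigma)=t(\gamma)$ on $M$. Thus $(t,d)$ is unramified at $\fp$.

Since $\cR$ has density $0$, the pseudo-representation on $M$ does not depend on $\cR$. Any given $\fq\notin\cS$ can be kept out of $\cR$, so the assertions at $\fq$ hold as well.

By Serre duality, $\rH^i(\Xb,\omega^k(-D)/\varpi^m)$ is dual to $\rH^{g-i}(\Xb,\omega^{2-k}\delta^{-1}/\varpi^m)$, and the weight $2-k$ satisfies our hypotheses. Trivialise $\delta$ as in \S\ref{hmv}. Reversing the isogenies shows that the transposes of $T_\fq$ and $S_\fq$ are $T_\fq S_\fq^{-1}$ and $S_\fq^{-1}$. This includes $\fq=\fp$: by (D1) both correspondences are given by morphisms of line bundles on the flat scheme $Y$, so they can be compared on the generic fibre. The dual of the pseudo-representation in weight $2-k$ therefore has the required properties.

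Finally, take the product of these pseudo-representations over the summands of $\rH_m$. By Chebotarev's theorem it has values in $\T_m$. This proves Theorem~\ref{thm:main}.\qed

\subsection{Proof of Theorem~\ref{thm:ram}}
Now $p$ and $e$ are arbitrary, $m=1$ and $\cF=\Omega^{(k-1)/2}/\varpi$. We need one more way of changing the weight.

\begin{lemma}\label{lem:free}
If $|a_\tau|=1$ and $a_{\tau-1}=0$, then $\rH^*[\cN^a;\cF]\simeq\rH^*[\cN^{a'};\cF]$ as Hecke modules, for some $a'$ with $|a'|=|a|+\mathbf h_\tau$.
\end{lemma}

\begin{proof}
By \eqref{hodge} and \eqref{conj} there are functorial injections $\omega_\tau\to\omega_{\tau-1}^{p_\tau}$ and $\nu_{\tau-1}^{p_\tau}\to\nu_\tau$ with divisor $Z_\tau$. So it suffices to show that an automorphic line bundle $\cM$ has no cohomology on $Z_\tau$ if its weights at $(\tau-1,\tau)$ are $(1+p_\tau,1)$ or $(1,0)$.

Let $Y'=Y_{\{\tau\}}$. On $Y'$, the kernel of $\psi^*$ on $\cP_\tau(A_1)$ is the subbundle in both \eqref{hodge} and \eqref{conj}. The same is true of the image of $\psi^*$ in $\cP_{\tau+1}(A_0)$. Hence $\pi_2(Y')\subset Z_\tau$ and $\pi_1(Y')\subset Z_{\tau+1}$. Moreover $\pi_2$ maps $Y'\cap Y_\varnothing$ onto $Z_\tau$, and $\pi_1$ is finite there. By (D2) and the symmetry $w$, the fibres of both maps are products of $\PP^1$ with a local Artinian scheme, and both maps are flat over these smooth divisors.

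In a first order deformation inside $Y'$ which fixes $A_1$, each line $\omega_\sigma(A_0)$ with $\sigma\ne\tau$ is determined by $\psi^*$. By Grothendieck--Messing theory the fibres of $\pi_2$ are thus smooth. So $\rH^*(Z_\tau,\cM)=\rH^*(Y',\pi_2^*\cM)$.

Let $s$ be the degree of $\omega_{\tau-1}(A_1)$ on a reduced fibre of $\pi_1$. By \eqref{inout}, $\omega_\tau(A_1)$ has degree $-p_\tau s$, and all other $\omega_\sigma(A_1)$ have degree $0$. So $\pi_2^*\cM$ has degree $s$ in both cases. By (D1) and adjunction, the canonical class of $Y'$ is $2\omega_\tau(A_0)+2\sum_{\sigma\ne\tau}\omega_\sigma(A_1)$, of degree $2s$. It restricts to the dualising sheaf of the fibre, so $s=-1$. Hence $\rR\pi_{1*}\pi_2^*\cM=0$.
\end{proof}

By duality, as in \S\ref{main-proof}, we may assume that $\theta$ occurs in $\rH^*(\Xb,\omega^k/\varpi)$. Multiplication by $\xi$ gives a prime-to-$p$ quasi-isogeny from $A/A[\fp]$ to $A$. It defines a central tame operator $\langle\xi\rangle$, and $S_\fp=q^{-1}\Nm_{F/\Q}(\xi)\langle\xi\rangle$ in weight $k$. Let $\theta_1$ be the eigensystem which agrees with $\theta$ on the tame operators, including $\langle\xi\rangle$, and sends $U$ (or $T$) to $\alpha_1$. We show that $\theta_1$ occurs in a $\fp$-ordinary module. Suppose that it does not.

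\emph{Large weights.} Call $\sum|a_\tau|$ the mass of $a$. If the mass exceeds $n$, some entry of $|a|$ is at least $2$. By Lemma~\ref{lem:move}(a) we can move a unit from there round the cycle until it fills a zero entry. Repeating this, we reach very regular weights. By Lemma~\ref{lem:move}(b) and Proposition~\ref{prop:ord}, $\theta_1$ therefore does not occur in $\rH^*_\infty[\cN^a;\cJ]$ for $\cJ$ injective. Using an adapted resolution, which exists for all $p$ and $e$, we see that it does not occur in $\rH^*[\cN^a;\cF]$ either.

\emph{Reduction to $|a|=\one$.} By Proposition~\ref{prop:double}, $\theta_1$ occurs in $\rH^*(E_1;\cF)$. For each block, with last element $\tau$, filter the sheaf of $E_1/\varpi$ by its multiples of $y_\tau$, and filter one factor $\cA_b$ by $\cA'_b$. By Lemma~\ref{lem:raynaud} this is a filtration of links. By the same lemma and \eqref{reduce}, its graded pieces are equivalent to links with bundles $\cN^a$, where $|a|=\sum_\tau\mathbf h_\tau\ne0$. So by (L2), $\theta_1$ occurs in $\rH^*[\cN^a;\cF]$ for such an $a$.

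As long as $|a|\ne\one$, either Lemma~\ref{lem:move}(a) or Lemma~\ref{lem:free} applies, and lets us add some $\mathbf h_\tau$ to $|a|$. The mass never decreases, and it can stay constant for only finitely many consecutive steps. As it cannot exceed $n$, we arrive at $|a|=\one$. In particular $\one\in\Lambda$. Now $\Lambda$ is killed by the map sending $\mathbf e_\tau$ to the character $\tau$ of $\F_q^\times$, and $\one$ is sent to the $e$-th power of the norm to $\F_p^\times$. Hence $p-1\mid e$.

\emph{The case $|a|=\one$.} Choose an injective $\cJ$ such that $\theta_1$ occurs in $\rH^*_\infty[\cN^a;\cJ]$. In any weight with $|a|=\one$, replace the factor at $\tau$ by $\cP_\tau$. The graded pieces of \eqref{conj} have $\phi=0$ or $|a'|=\one+\mathbf h_\tau$. Moving the displaced unit round the cycle by Lemma~\ref{lem:move}(a) leads to mass $>n$, so $\theta_1$ does not occur for these pieces. Thus the connecting maps of \eqref{hodge} are isomorphisms after localisation at $\theta_1$. Composing them over all $\tau\in\Sigma$, we get isomorphisms
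\[
\cup\,z:\ \rH^i_\infty[\cN^{-\one};\cJ]_{\theta_1}\xrightarrow{\ \sim\ }\rH^{i+n}_\infty[\cN^{\one};\cJ]_{\theta_1},\qquad z\in\rH^n(\Xb_\F,\Omega_\Sigma),
\]
where $\Omega_\Sigma=\bigotimes_{\tau\in\Sigma}\Omega_\tau$. The right side vanishes for $i>0$, by Lemma~\ref{lem:nef} with $\Xi=\Q^{\Sigma'}$, together with \eqref{factor} and Lemma~\ref{lem:boundary}. So there is a $\theta_1$-eigenvector $f$ in degree $0$ on the left, and $f\cup z\ne0$.

On $\cM=\omega\otimes\cN^{-\one}$ the map $\iota=q^{-1}\psi^*$ is an isomorphism, and $T$ is $\iota$ followed by the trace of $\pi_{1*}\cO_Y$. Modulo $\varpi$ this trace is restriction to $Y_\Sigma\simeq X_\F$, as one sees on the ordinary locus. On $\omega\otimes\cN^{\one}=\cM\otimes\Omega_\Sigma$, the correspondence $T$ is the tensor product of $\iota$ with a correspondence $T_0$ on $\Omega_\Sigma$, which factors through restriction to $Y_\varnothing$. Twisting the connecting maps by $(\cM,\iota)^{-1}$ exhibits $z$ as the image of the constant function $1$, which the trace fixes modulo $\varpi$. So $T_0z=z$.

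As $w(Y_\varnothing)=Y_\Sigma$, on $Y_\varnothing$ we have $\iota\pi_2^*(Tf)=\pi_1^*(S'f)$, where $S'$ is $q^{-2}$ times the pull-back along $A\to A/A[\fp]$. The projection formula now gives
\[
\alpha_1^2\,f\cup z=T(Tf\cup z)=S'f\cup z .
\]
On $\cM\otimes\cJ$ we have $S'=q^{-2}\Nm_{F/\Q}(\xi)\Nm_{F_\fp/\Q_p}(\xi)\langle\xi\rangle$, which acts on $f$ by $q^{-1}\Nm_{F_\fp/\Q_p}(\xi)\,\alpha_1\alpha_2$. Hence $\alpha_1/\alpha_2\in\F_p^\times$. Together with $p-1\mid e$, this contradicts the hypothesis of the theorem.

So $\theta_1$ occurs in a subquotient of a classical module, and it is the reduction of an eigensystem of that module. Reducing the corresponding representation and semi-simplifying gives $\rho_\theta$, with an unramified quotient on which $\Frob_\fp$ acts by $\alpha_1$. As before, $\rho_\theta$ does not depend on $\cR$, and the same argument applies to $\alpha_2$.

If $\alpha_1\ne\alpha_2$, then locally at $\fp$ the representation $\rho_\theta$ is the sum of these two distinct quotients. If $\rho_\theta$ is a sum of two characters, one of them is unramified at $\fp$ with value $\alpha_1$. Their product is the ray class character $\fq\mapsto\theta(S_\fq)$, so the other is unramified at $\fp$ with value $\alpha_2$. This proves Theorem~\ref{thm:ram}.\qed

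\end{document}
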